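\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,slashed,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\tpa}{\overline{\partial}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\chib}{\underline{\chi}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\gf}{\mathfrak g}
\newcommand{\mk}{\mathbf m}
\newcommand{\ep}{\epsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\tv}{\tilde v}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{The weak null condition and the formation of trapped surfaces from small data}
\author{Claude}
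\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Minkowski space is unstable in $C^1$. There are smooth asymptotically flat vacuum initial data, arbitrarily close to the flat data in the weighted $C^1$ norm, whose development contains a closed trapped surface. The same instability occurs locally on Kerr and on every other vacuum background.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In wave coordinates the Einstein vacuum equations in $1+3$ dimensions are the quasilinear system
\begin{equation}\label{Ein}
\Box_g g_{\mu\nu}=F_{\mu\nu}:=2g^{\alpha\beta}g^{\gamma\delta}\big(\pa_\alpha g_{\mu\gamma}\,\pa_\beta g_{\nu\delta}-\Gamma_{\mu\alpha\gamma}\Gamma_{\nu\beta\delta}\big),
\end{equation}
where $\Gamma_{\mu\alpha\gamma}=\frac12(\pa_\alpha g_{\mu\gamma}+\pa_\gamma g_{\mu\alpha}-\pa_\mu g_{\alpha\gamma})$; see \cite{LSK} for this form. Small solutions of quadratic wave equations can blow up \cite{J}. The null condition of \cite{K,C1} prevents this, but \eqref{Ein} does not satisfy it. Minkowski space is stable all the same, by the theorem of Christodoulou--Klainerman \cite{CK}, and Lindblad--Rodnianski \cite{LR1,LR2} traced this to a weak null condition. Lindblad--Tohaneanu \cite{LT} proved global existence for a semilinear model with this structure on slowly rotating Kerr backgrounds. Stability of Kerr itself is the subject of \cite{KS,H,Sz}. The decay required of perturbations of Minkowski space was lowered in \cite{B,S1,LOW}, and Shen \cite{S2} has reached the borderline rate. Chen--Klainerman \cite{ChK2} construct data that are borderline in the sup norm, with a view to finding an instability. The stability theorems all assume that the curvature is small.

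In the other direction, Christodoulou \cite{C3} showed that a short incoming pulse can create a trapped surface. This was extended in \cite{KR,KLR,RT,LuR,ChK1}, and to Cauchy data in \cite{LY}. The weakest pulses known to collapse are those of An--Luk \cite{AL}, which are small in $H^s$ for $s<3/2$; see also \cite{LM}. In these works the dimensionless amplitude $r|\pa g|$ of the incoming wave, at distance $r$ from the focus, exceeds a large constant. Its square is essentially the luminosity of the wave.

This leaves the question of whether there is a threshold amplitude below which vacuum waves cannot collapse. Linear theory suggests that there is: by Kirchhoff's formula, a free wave with small $C^1$ data stays uniformly small however it is focused. We show that for Einstein's equations there is no threshold.

\subsubsection{The blue shift}
Consider a light cone with shear $\hat\chi$ whose sections have area radius $t$. By Raychaudhuri's equation, the frequency of a ray along the cone changes by the factor
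\[
B=\exp\int\tfrac12 t|\hat\chi|^2\,dt .
\]
Waves of amplitude $\ep$ give $B\approx t^{c\ep^2}$. The weak null condition tolerates slow growth of this kind, and it does no harm to a solution with a single length scale. We send in a long train of weak waves, each shorter than the one before by a fixed factor, followed by a much thinner pulse. On its way in, the pulse meets all the other waves on their way out, and it is amplified by each of them. After about $\ep^{-2}\log(1/\ep)$ crossings it is strong enough to collapse.

A blue shift also drives the instability of naked singularities \cite{C2,LL,An}, and one of size $\ep^2$ occurs in the self-similar vacuum solutions of \cite{RS,SR}. A hierarchy of weak beams is used in Moschidis' proof of the instability of anti-de Sitter space for Vlasov matter \cite{Mo}. Here there is no singular background, reflecting boundary, matter or symmetry.

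\subsubsection{Statement of the results}

\begin{theorem}\label{main}
For every $\ep>0$ there is a smooth solution $(\bar g,k)$ of the vacuum constraint equations on $\R^3$ such that
\begin{equation}\label{small}
\la x\ra\,|\bar g_{ij}-\delta_{ij}|+\la x\ra^2\big(|\pa\bar g_{ij}|+|k_{ij}|\big)\le\ep ,
\end{equation}
and such that the future development of the ball $\{|x|<\ep\}$ contains a closed trapped surface. In particular, by Penrose's theorem \cite{P}, the maximal development of $(\bar g,k)$ is future null geodesically incomplete.
\end{theorem}

\begin{corr}\label{local}
Let $(\bar g_0,k_0)$ be smooth vacuum initial data, and let $p$ be a point with $k_0(p)=0$. There is a ball $U$ about $p$ with the following property. For every $\ep>0$ there are smooth vacuum data $(\bar g,k)$ on $U$ with
\[
\|\bar g-\bar g_0\|_{C^1(U)}+\|k-k_0\|_{C^0(U)}\le\ep ,
\]
such that the future development of the $\ep$-ball about $p$ contains a closed trapped surface.
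\end{corr}

Every point of a vacuum spacetime, for instance of the Kerr exterior, lies on a slice with $k_0(p)=0$. Our data have large curvature, so there is no conflict with the stability theorems. We make no claim about the final state of the collapse.

\subsubsection{Structure of the proof}
The train of waves is built backward in time. In Section~\ref{sec:cone} we prescribe the geometry of the light cone along which the last pulse will travel. In Sections~\ref{sec:energy} and~\ref{sec:boot} we solve \eqref{Ein} inside this cone, uniformly in the number of waves. It was observed in \cite{LT} that contraction with a null frame does not commute with the wave operator well enough to give separate energy estimates for the components. Our norms are scale invariant, and in these norms the commutator is harmless. The weights are related to those of \cite{Al,Ke,HV}. In Section~\ref{sec:improved} we show that the train stays small in $C^1$. In Section~\ref{sec:pulse} we add the pulse. Section~\ref{sec:proof} completes the data and proves the theorem.

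\section{The metric on the light cone}\label{sec:cone}

Until Section~\ref{sec:pulse} time runs backward, so that the spacetime expands from a flat region. For $(t,y)\in\R^{1+3}$ let
\[
r=|y|,\qquad \theta=y/r,\qquad u=t-r,\qquad w=u/t,\qquad z=\log t,\qquad L=\pa_t+\pa_r .
\]
Let $\D=\{t\ge\frac12,\ u\ge0\}$, $\D_T=\D\cap\{t\le T\}$ and $C=\D\cap\{u=0\}$. The Minkowski metric is $\mk$. Implicit constants are independent of $\ep$ and $T$. For quantities on $C$, the notation $O(\ep^j)$ includes any fixed number of derivatives in $(z,\theta)$, uniformly in $z$.

\subsection{The characteristic data}
Let $Y_1,\dots,Y_5$ be an $L^2$-orthonormal basis of the trace free Hessians of the second spherical harmonics, and put $Y_{n+5}=Y_n$. Rotations act orthogonally on this space. So if $Q$ is an equivariant quadratic map from it to tensor fields on $\mathbb S^2$, then $\sum_{n=1}^5Q(Y_n)$ is rotation invariant. In particular $\sum_{n=1}^5|Y_n|^2$ is constant. Fix $0\ne f_0\in C_c^\infty(0,1)$ and set
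\[
\psi(z,\theta)=\sum_{n\ge1}f(z-n)Y_n(\theta),\qquad f=(\pa_z+1)(\pa_z+2)f_0 .
\]
We prescribe that $C$ is null with generator $L$, and that its sections have the metric $t^2\hat g$, where $\hat g=\mathring g(e^{\ep\psi}\cdot,\cdot)$ and $\mathring g$ is the round metric. Since $\psi$ is trace free and commutes with $\psi'=\pa_z\psi$, the null second fundamental form is given by $\tr\chi=2/t$ and $t\hat\chi=\ep\psi'/2$. Raychaudhuri's equation then says that $\nabla_LL=\kappa L$ with $t\kappa=\ep^2|\psi'|^2/8$. Hence, for some $c>0$,
\begin{equation}\label{blue}
B:=\exp\int_1^t\kappa\,dt',\qquad \log B=c\,\ep^2z+O(\ep^2),
\end{equation}
and $B$ is independent of $\theta$ when $z\in1+5\mathbb N$.

On $\D_2$ we take $g=\mk$. By \cite{Re,Lu}, smooth characteristic data that satisfy the constraints have a smooth vacuum development in a one-sided neighborhood of any compact part of the initial hypersurfaces. This gives a vacuum metric $g$ in a collar along the inner side of $C$.

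Let $\Lb$ be the other null normal of the sections, with $g(L,\Lb)=-2$. Let $\chib$ be its second fundamental form and $\zeta$ the torsion, regarded as a one-form on $\mathbb S^2$. Put $q=2+t\tr\chib$. Let $\Theta$ denote the components of $t\hat\chib$ in the orthonormal frame obtained by applying $t^{-1}e^{-\ep\psi/2}$ to a round one. This frame is parallel along $L$ for the induced connection.

\begin{lemma}\label{lem:cone}
The quantities $\zeta$, $q$ and $\Theta$ are $O(\ep)$.
\end{lemma}

\begin{proof}
We use the null structure equations together with the Gauss and Codazzi equations; see \cite{C3,Lu}. With the operators and the Gauss curvature $\hat K$ of $\hat g$, they read
\begin{align*}
(\pa_z+2)\zeta&=\tfrac\ep2\dv\psi'-d(t\kappa),\\
(\pa_z+1+t\kappa)q&=2t\kappa-2(\hat K-1)-2\dv\zeta+2|\zeta|^2,\\
(\pa_z+t\kappa)\Theta&=-\nabla\hat\otimes\zeta+\zeta\hat\otimes\zeta+\tfrac\ep4(2-q)\psi'=:\mathcal S .
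\end{align*}
The first two equations are damped. So $\zeta$ and $q$ are $O(\ep)$, and they have Taylor expansions in $\ep$ with uniform remainders. Write $\mathcal S=\ep\mathcal S_1+\ep^2\mathcal S_2+O(\ep^3)$.

By the choice of $f$, the first order terms of $\zeta$ and $q$ produced by the $n$-th summand of $\psi$ are supported in $(n,n+1)$. Their contribution to $\mathcal S_1$ is the $z$-derivative of a function with the same support. Thus $I_1=\int_0^z\mathcal S_1$ is $O(1)$.

It also follows that different summands do not interact at second order. So $\mathcal S_2=\sum_nQ(z-n;Y_n)$, where $Q(z;\cdot)$ is equivariant and quadratic, vanishes for $z\le0$, and decays like $e^{-2z}$. The sum of $\int Q(z;Y_n)\,dz$ over five consecutive $n$ is a rotation invariant trace free symmetric tensor, hence zero. Thus $I_2=\int_0^z\mathcal S_2$ is $O(1)$ as well.

Finally $(\pa_z+t\kappa)(\Theta-\ep I_1-\ep^2I_2)=O(\ep^3)$. By \eqref{blue}, integrating this equation loses only a factor $\ep^{-2}$.
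\end{proof}

\subsection{Wave coordinates}
Extend the functions $y^\mu=(t,y)$ from $C\cup\D_2$ to the collar by solving the linear characteristic problem $\Box_gy^\mu=0$. On $C$ this equation is
\[
(\pa_z+1+t\kappa)\Lb y^\mu=t\big(\slashed\Delta y^\mu-2\zeta\cdot\slashed\nabla y^\mu\big)+\tfrac12(2-q)Ly^\mu .
\]
It is damped, so $\Lb y^\mu=(1,-\theta)+O(\ep)$. Since
\[
g(\nabla y^\mu,\nabla y^\nu)=-\tfrac12(Ly^\mu\,\Lb y^\nu+\Lb y^\mu\,Ly^\nu)+\slashed\nabla y^\mu\cdot\slashed\nabla y^\nu,
\]
the $y^\mu$ are coordinates near $C$. In these coordinates $h=g-\mk$ satisfies
\begin{equation}\label{oncone}
h=O(\ep),\qquad g^{uu}:=g^{\alpha\beta}u_\alpha u_\beta=0\qquad\text{on }C,
\end{equation}
where $u_\alpha=\pa_\alpha u$.

\section{Weighted energy estimates}\label{sec:energy}

\subsection{Vector fields and spaces of functions}
Let $Z$ range over the rotations, the boosts and the scaling vector field. These are tangent to $C$. Define tangential derivatives by $\pa_\alpha=u_\alpha\pa_t+\tpa_\alpha$, so that $\tpa_0=0$ and $\tpa_i=\pa_i+\theta_i\pa_t$.

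For $w\le\frac34$, the three families $\{Z\}$, $\{t\tpa,u\pa\}$ and $\{\pa_z,w\pa_w,\pa_\theta\}$ span the same module over the smooth functions of $y/t$. The last family is taken in the coordinates $(z,w,\theta)$. For $w\ge\frac14$ the same holds for $\{Z\}$ and $\{t\pa\}$. Fix a cutoff $\eta(w)$ equal to $1$ for $w\le\frac14$ and to $0$ for $w\ge\frac12$. In norms, expressions involving $\theta$ are understood to be cut off in this way.

For functions on $\D_T$ let
\[
[f]_a^2=\sup_{1\le T'\le T}\int_{T'/2\le t\le T'}w^{2a-1}|f|^2\,\frac{dy\,dt}{t^4},\qquad \|f\|_a=\sum_{|I|\le6}[Z^If]_a ,
\]
\[
\|f\|_\A=\inf_{f=f_1+f_2}\Big(\sum_{|I|\le6}\sup|Z^If_1|+\|f_2\|_0\Big).
\]
Near $C$ the measure $w^{-1}t^{-4}dy\,dt$ is comparable to $dz\,d\log w\,d\theta$. Sobolev's inequality on unit cubes therefore gives
\begin{equation}\label{sob}
|Z^If|\lesssim w^{-a}\|f\|_a,\qquad |I|\le3 .
\end{equation}
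By the Leibniz rule, $\A$ is a Banach algebra, and
\begin{equation}\label{prod}
\|f\tilde f\|_{a+b}\lesssim\|f\|_a\|\tilde f\|_b,\qquad \|f\tilde f\|_a\lesssim\|f\|_\A\|\tilde f\|_a,\qquad \|wf\|_{a-1}\lesssim\|f\|_a .
\end{equation}
Moreover $\|f\|_a\lesssim\|f\|_\A$ for $a>0$. Analytic functions of small elements of $\A$ are estimated by their power series.

\subsection{The energy estimate}
Let $g$ be a smooth metric on $\D_T$ in wave coordinates, with $g^{uu}=0$ on $C$. Assume that
\[
\E_0:=\|h\|_\A+\|Zh\|_\A+\|t\pa h\|_{1/4}
\]
is small. Put $\gf^{\alpha\beta}=|g|^{1/2}g^{\alpha\beta}$, so that $\pa_\alpha\gf^{\alpha\beta}=0$. Then $\pa_t\gf^{uu}=-u_\beta\tpa_\alpha\gf^{\alpha\beta}$, and hence $\|\pa_w\gf^{uu}\|_\A\lesssim\E_0$. Now $\gf^{uu}/w=\int_0^1(\pa_w\gf^{uu})(\lambda w)\,d\lambda$, and dilations in $w$ are uniformly bounded on $\A$. So
\begin{equation}\label{guu}
\|t\pa_t\gf^{uu}\|_\A+\|\gf^{uu}/w\|_\A+\|g^{uu}/w\|_\A\lesssim\E_0 .
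\end{equation}

\begin{lemma}\label{lem:energy}
Let $a\in\{\frac18,\frac14\}$. If $\phi$ is smooth and vanishes on $C\cup\D_2$, then
\[
\|t\pa\phi\|_a+\|Z\phi\|_{a-1/2}\lesssim\|t^2\Box_g\phi\|_a .
\]
\end{lemma}

\begin{proof}
Let $\tilde\Box=\gf^{\alpha\beta}\pa_\alpha\pa_\beta=|g|^{1/2}\Box_g$ and
\[
J^\alpha=-\gf^{\alpha\beta}\pa_\beta\phi\,\pa_t\phi+\tfrac12\delta^\alpha_0\,\gf^{\beta\gamma}\pa_\beta\phi\,\pa_\gamma\phi .
\]
Then $J^0\approx|\pa\phi|^2$, and
\[
u_\alpha J^\alpha=\tfrac12\gf^{ij}\tpa_i\phi\,\tpa_j\phi-\tfrac12\gf^{uu}(\pa_t\phi)^2,\qquad
\pa_\alpha J^\alpha=-\tilde\Box\phi\,\pa_t\phi+\tfrac12\pa_t\gf^{\beta\gamma}\pa_\beta\phi\,\pa_\gamma\phi .
\]
By \eqref{sob} and \eqref{guu}, both $u^{-1}\gf^{uu}(\pa_t\phi)^2$ and the last term are bounded by
\[
C\E_0\,t^{-1}\big(|\pa\phi|^2+w^{-1/4}|\pa\phi||\tpa\phi|\big).
\]
Integrate $\pa_\alpha(WJ^\alpha)$ over $\D_{T'}$, with the weight $W=u^{-(1-2a)}t^{-(2a-1/8)}=t^{-7/8}w^{2a-1}$. Both exponents in parentheses are positive. The flux through $u=u_0$ is $O(u_0^{2a})$ as $u_0\to0$, and the flux through $t=T'$ has the favorable sign. Absorbing the errors, we get
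\[
\int_{\D_{T'}}t^{-1}W\big(|\pa\phi|^2+w^{-1}|\tpa\phi|^2\big)\lesssim\int_{\D_{T'}}tW|\tilde\Box\phi|^2\lesssim (T')^{1/8}[t^2\tilde\Box\phi]_a^2 .
\]
Since $|Z\phi|\lesssim t|\tpa\phi|+u|\pa\phi|$, this is the lemma with $[\,\cdot\,]$ in place of $\|\cdot\|$.

We apply this estimate to $Z^I\phi$, $|I|\le6$, which also vanishes on $C$. With $H=\gf-\mk^{-1}$ we have
\[
\tilde\Box-\Box=H^{\alpha\beta}\tpa_\alpha\pa_\beta+H^{\alpha\beta}u_\alpha\tpa_\beta\pa_t+(\gf^{uu}/w)\,w\pa_t^2 .
\]
So $t^2(\tilde\Box-\Box)$ is a sum of terms $A\,Z^{\le1}t\pa$ with $\|A\|_\A\lesssim\E_0$. Up to bounded factors, its commutator with $Z^I$ is a sum of terms $Z^JA\cdot Z^K(t\pa\phi)$ with $|J|,|K|\le6$ and $|J|+|K|\le7$. One of $|J|$, $|K|$ is at most $3$. By \eqref{sob} these terms contribute $C\E_0\|t\pa\phi\|_a$, which can be absorbed.
\end{proof}

\section{The bootstrap argument for the Einstein equations}\label{sec:boot}

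\subsection{The weak null structure}
Let $N=\nabla u$ and $p=\pa_th$, so that $\pa_\alpha h=u_\alpha p+\tpa_\alpha h$. The wave coordinate condition says that
\begin{equation}\label{G}
G_\mu:=p_{\mu\nu}N^\nu-\tfrac12(\tr_gp)\,u_\mu=-g^{\alpha\beta}\big(\tpa_\alpha h_{\beta\mu}-\tfrac12\tpa_\mu h_{\alpha\beta}\big).
\end{equation}
Let $p_{TT}=p(\tpa_i,\tpa_j)\,dy^idy^j$ be the tangential part of $p$. Then $p=p_{TT}+du\otimes\xi+\xi\otimes du$ for some one-form $\xi$.

All contractions below are with $g$. The part of $F$ that is quadratic in $p$ is
\begin{equation}\label{Fpp}
g^{uu}p^2-pN\otimes pN+du\otimes p^2N+p^2N\otimes du-\tfrac12|p|^2\,du\otimes du .
\end{equation}
By \eqref{G} this equals $P(p)\,du\otimes du$, where $P(p)=\frac14(\tr p)^2-\frac12|p|^2$, up to terms of the form $g^{uu}\,p\,p$ and $G\,p$. Expanding $P$, we also find
\[
P(p)=P(p_{TT})-2\la G,\xi\ra+g^{uu}|\xi|^2 .
\]
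Therefore, with coefficients analytic in $(\theta,h)$,
\begin{equation}\label{bad}
\Box_gh=p_{TT}\,p_{TT}+\tpa h\,\pa h+g^{uu}\,\pa h\,\pa h .
\end{equation}

Next let $X=c^i\tpa_i$ with constant $c^i$, and let $h_{XX}=h(X,X)$. We claim that
\begin{equation}\label{good}
\Box_gh_{XX}=4p(X,\nabla_NX)+G(X)^2-g^{uu}|p(X,\cdot)|^2+R_X,
\end{equation}
where $t^2R_X$ is an analytic function of $(y/t,h,t\tpa h)$ that vanishes when $h=\tpa h=0$.

To see this, split $\Gamma=\Gamma'+\overline\Gamma$ into the parts formed from $u_\alpha p$ and from $\tpa_\alpha h$. Since $Xu=0$, the part of $F(X,X)$ that is quadratic in $p$ is $g^{uu}|p(X,\cdot)|^2-G(X)^2$. The part linear in $p$ is $4p(X,\overline\Gamma(N,X))$. Derivatives falling on $X$ add $4p(X,N(X^\mu)\pa_\mu)$ and terms free of $p$. Now \eqref{good} follows from
\[
\nabla_NX=N(X^\mu)\pa_\mu+\overline\Gamma(N,X)+\Gamma'(N,X),\qquad
\Gamma'(N,X)=\tfrac12\big(g^{uu}p(X,\cdot)^\sharp-G(X)N\big).
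\]
These formulas also show that $\|t\nabla_NX\|_\A\lesssim\E_0$. Since $g(N,X)=0$, the transversal component of $\nabla_NX$ is
\begin{equation}\label{transv}
du(\nabla_NX)=-g(\nabla_NN,X)=-\tfrac12X(g^{uu}).
\end{equation}

\subsection{Global existence inside the cone}

\begin{proposition}\label{prop:global}
For small $\ep$, the metric of Section~\ref{sec:cone} extends to a smooth vacuum metric on $\D$ in wave coordinates. It satisfies
\begin{equation}\label{ptwise}
|Z^Ih|+w^{1/4}|Z^I(t\pa h)|\lesssim\ep,\qquad|I|\le3 .
\end{equation}
\end{proposition}

\begin{proof}
Suppose that the solution exists on $\D_T$. Let $h^0(t,y)=\eta(w)h(t,t\theta)$ and $h^1=h-h^0$. By \eqref{oncone}, $|\pa^jh^0|\lesssim\ep t^{-j}$. Let $h^1_{TT}$ denote the functions $\eta\,h^1(\tpa_i,\tpa_j)$, and put
\[
\E_1=\ep+\|t\pa h^1\|_{1/4}+\|Zh^1\|_{-1/4},\qquad \E=\E_1+\|t\pa h^1_{TT}\|_{1/8}.
\]
Then $\E$ is continuous in $T$ and equals $\ep$ at $T=2$. Assume that it is small.

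Integrating \eqref{sob} from $C$ gives $|h^1|\lesssim\E_1w^{3/4}$. Hence $\|h^1\|_{-1/4}\lesssim\E_1$ and $\E_0\lesssim\E_1$. By \eqref{prod} and \eqref{guu}, each term of \eqref{bad}, multiplied by $t^2$, is bounded by $C\E^2$ in $\|\cdot\|_{1/4}$. For the first term this uses $\frac18+\frac18=\frac14$. Where $w\ge\frac14$ no structure is needed. Also $\|t^2\Box_gh^0\|_\A\lesssim\ep$. Lemma~\ref{lem:energy} gives
\[
\E_1\lesssim\ep+\E^2 .
\]

We turn to \eqref{good}. Let $g_0^{uu}$ be the function $g^{uu}$ formed from $\mk+h^0$. It is smooth and vanishes on $C$, so it is $w$ times a function whose $Z$-derivatives are $O(\ep)$. The difference $g^{uu}-g_0^{uu}$ is $h^1$ times an analytic function of $(\theta,h,h^0)$. Hence $\|Zg^{uu}\|_{-1/4}\lesssim\E$. By \eqref{transv}, the transversal component of $\nabla_NX$ contributes at most $C\E^2$ to $t^2\Box_gh_{XX}$ in $\|\cdot\|_0$. The tangential component multiplies only $p_{TT}$, and contributes at most $C\E^2$ in $\|\cdot\|_{1/8}$.

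The next two terms of \eqref{good} contribute at most $C\E^2$ in $\A$, by \eqref{G}, \eqref{guu} and \eqref{prod}. The term $R_X$ and the commutator with $\eta$ contribute at most $C\E_0\lesssim\E_1$ in $\A$. By polarization and Lemma~\ref{lem:energy},
\[
\|t\pa h^1_{TT}\|_{1/8}\lesssim\E_1+\E^2 .
\]
So $\E\lesssim\ep+\E^2$, and by continuity $\E\lesssim\ep$. This implies \eqref{ptwise} on $\D_T$.

On any bounded time interval, uniqueness shows that the solution agrees with the smooth metric of Section~\ref{sec:cone} in a collar of fixed width along $C$. Away from $C$, \eqref{ptwise} bounds it in $C^3$. The usual continuation criterion for \eqref{Ein} then extends it past $T$, and the wave coordinate condition propagates.
\end{proof}

\section{Improved pointwise bounds}\label{sec:improved}

\subsection{The tangential components}
The bound \eqref{ptwise} for $\pa h$ degenerates at $C$. We remove this loss for $\dot h:=t\,p_{TT}$.

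\begin{proposition}\label{prop:TT}
On $C$ we have $\dot h=O(\ep)$. For $w\le\frac14$ we have $|\dot h|\lesssim\ep$.
\end{proposition}

\begin{proof}
On $C$ we have $N=-\varpi L$, with $\varpi=1+O(\ep)$. By \eqref{G}, $\dot h(X,L)=-tG(X)/\varpi=O(\ep)$ there. For the components tangent to the spheres, write $\pa_t=\Lb/(\Lb u)+V_0$ with $V_0$ tangent to $C$. Then $p=\mathcal L_{\pa_t}g$ restricts to $2\chib/(\Lb u)+\mathcal L_{V_0}g$, and the last term involves only the metric induced on $C$. The sum vanishes for $\ep=0$, so the first claim follows from Lemma~\ref{lem:cone}.

Let $f|_C$ denote the value of $f$ at $w=0$, with the same $(z,\theta)$, and put $\Delta=\dot h-\dot h|_C$. By \eqref{ptwise},
\begin{equation}\label{reg}
|Z^Ih-(Z^Ih)|_C|\lesssim\ep w^{3/4}\quad(|I|\le3),\qquad |g^{uu}|+|Zg^{uu}|\lesssim\ep w^{3/4}.
\end{equation}
With \eqref{G} this gives
\begin{equation}\label{DeltaL}
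|\Delta(L,\cdot)|\lesssim\ep w^{1/2}.
\end{equation}

In the coordinates $(u,y)$, whose coordinate vector fields are $\pa_t$ and $\tpa_i$,
\[
\Box_g\phi=V(\pa_t\phi)+(\Box_gu)\pa_t\phi+g^{kl}\tpa_k\tpa_l\phi,\qquad V=g^{uu}\pa_t+2N^k\tpa_k .
\]
We have $tL=\pa_z-w\pa_w$. So \eqref{guu} and \eqref{reg} give
\[
tV=-2\varpi\mathcal L+E\cdot Z,\qquad \mathcal L=\pa_z-(1+b)w\pa_w,\qquad |b|\lesssim\ep,\qquad |E|\lesssim\ep w^{3/4}.
\]
On $C$ we also have
\[
\Box_gu=-\varpi\tr\chi-g(\nabla_LN,\Lb)=-\varpi(2/t+2\kappa)-2L\varpi .
\]
Multiply \eqref{good} by $t^2$. In the coefficients of $\dot h$, and in the terms free of $p$, replace everything by its value on $C$. By \eqref{ptwise}, \eqref{transv} and \eqref{reg}, the error is at most $C\ep w^{1/2}$. The same bound holds for $t^2g^{uu}|p|^2$. Subtracting the equation on $C$, we obtain
\[
\big|(\mathcal L+t\kappa)\big(\varpi\Delta(X,X)\big)-2\varpi\,\Delta(X,t\nabla_LX|_C)\big|\lesssim\ep w^{1/2}.
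\]

The left side is tensorial in $X$, so we may take $X$ from the orthonormal frame $e_A$ of Section~\ref{sec:cone}. For this frame $t\nabla_Le_A=O(\ep)L$. By \eqref{DeltaL},
\[
\big|(\mathcal L+t\kappa)\big(\varpi\Delta(e_A,e_B)\big)\big|\lesssim\ep w^{1/2}.
\]
Follow $\mathcal L$ backward until $w=\frac14$ or $t=2$, where $|\Delta|\lesssim\ep$. Along the way $w$ grows exponentially in $-z$, and $\kappa\ge0$. Hence $|\Delta|\lesssim\ep$.
\end{proof}

\subsection{A change of coordinates}
The remaining components of $\pa_th$ can be removed by a change of gauge.

\begin{lemma}\label{lem:gauge}
For every $R\ge4$ there are new coordinates $(t,y)$ on the part $|t-R|\le R/4$ of $\D$, which agree with the old ones on $C$, such that
\[
|g-\mk|+R|\pa g|\lesssim\ep .
\]
On $C$, both $g-\mk$ and $R\pa g$ are $O(\ep)$, and $g(L,\cdot)=-du$.
\end{lemma}

\begin{proof}
By scaling we may assume that $R=1$. We work in the coordinates $(u,y)$, with $u\le\frac18$. Let $\mathbf n$ be the vector field close to $\pa_t$ defined by
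\[
g(\mathbf n,\mathbf n)=-1,\qquad g(\mathbf n,\tpa_i)=\mk(\pa_t,\tpa_i)=-\theta_i .
\]
It is a smooth function of $(\theta,h)$, so $\mathbf n-\pa_t$ satisfies \eqref{ptwise}. Let $\Phi(u,y)$ be the point reached from $(0,y)\in C$ by following $\mathbf n$ for time $u$, and let $\Phi^u$, $\Phi^k$ be its components. We claim that
\[
|\tpa^I(\Phi-\mathrm{id})|\lesssim\ep u,\qquad |\pa_u\tpa^I(\Phi-\mathrm{id})|\lesssim\ep,\qquad |I|\le2 .
\]
This follows from the variational equations and Gronwall's inequality. Indeed, $|\pa\tpa^{\le1}\mathbf n|\lesssim\ep u^{-1/4}$ is integrable, $|\pa_u^2\mathbf n|\lesssim\ep u^{-5/4}$, and each $\pa_u$ falling on $\mathbf n$ comes with a factor $\tpa^J\Phi^u$.

The components of $\tilde g=\Phi^*g$ are
\[
\tilde g_{uu}=-1,\qquad \tilde g_{ui}=-\theta_k\,\tpa_i\Phi^k+g(\mathbf n,\pa_t)\,\tpa_i\Phi^u,\qquad
\tilde g_{ij}=g(\tpa_k,\tpa_l)\,\tpa_i\Phi^k\tpa_j\Phi^l+\cdots,
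\]
where the omitted terms contain a factor $\tpa\Phi^u$. When these are differentiated once, $\pa_th$ occurs either as $p_{TT}$ or multiplied by a derivative $\tpa\Phi^u$ of size $\ep u$, which vanishes on $C$. So Proposition~\ref{prop:TT} gives both assertions.

For $\frac1{16}\le u\le\frac18$, the map $\Phi$ is within $C\ep$ of the identity in $C^2$. We interpolate there between $\Phi$ and the identity.
\end{proof}

\section{Propagation of a thin pulse}\label{sec:pulse}

From now on $\ep$ is fixed and the time orientation is reversed. Thus $C$ is an incoming null hypersurface, and $\D$ lies to its past. Extend $g$ smoothly across $C$ in any way.

Define $s$ on $C$ by $Ls=-2B$, with $s=-2$ at $t=1$. Then $n=\pa_s=-L/(2B)$ is future directed and geodesic. Let $\ell$ be the null normal of the spheres $\{s=\text{const}\}$ with $g(\ell,n)=-1$. Following the geodesics tangent to $\ell$ for affine time $v$ gives coordinates $(s,v,\theta)$ near any compact part of $C$, with $v>0$ outside $\D$. In these coordinates $\ell=\pa_v=-\nabla s$.

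A trace free symmetric tensor on the sphere $t=1$ is carried to the other spheres by the induced parallel transport along $n$. We regard it as a spacetime tensor by orthogonal projection onto the spheres.

\begin{lemma}\label{lem:pulse}
Fix $s_0<-2$. Let $\Pi(\tv)$ be a smooth family of such tensors, compactly supported in $0<\tv<1$. For small $\delta>0$ there is a smooth vacuum metric $g_\delta$ on $\{s_0\le s\le-1,\ 0\le v\le3\delta\}$, in the same gauge, which agrees with $g$ to infinite order at $v=0$ and satisfies
\begin{equation}\label{pulse}
\pa_vg_\delta=\pa_vg|_{v=0}+2t^{-1}\Pi(v/\delta)+\delta^{1/2}\mathcal R .
\end{equation}
Here $\mathcal R$ is bounded as $\delta\to0$, together with all its derivatives in $(s,v/\delta,\theta)$. Moreover $v/\delta+s/|s_0|$ is a time function.
\end{lemma}

\begin{proof}
We rescale the equations so that they depend regularly on $\delta^{1/2}$; compare \cite{RT,ChK1}. In this proof the letters have their meaning from Newman--Penrose \cite{NP}.

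Choose the tetrad $(\ell,n,m,\bar m)$ parallel along $\ell$. On $C$ take $m$ tangent to the spheres and transported as above. The vector $m$ exists only locally on the sphere. The equations are covariant under a change of the local frame, so they form a system on a bundle. Write
\[
n=\pa_s+U\pa_v+X,\qquad m=\omega\pa_v+\xi,
\]
with $X$ and $\xi$ angular. On $C$ we have $U=X=\omega=\nu=\gamma=0$ and $\mu=\pa_s\log t$. With $'=\pa_v$ and $\tau=\bar\alpha+\beta$, the radial equations are
\begin{align*}
\xi'&=\rho\xi+\sigma\bar\xi,&\omega'&=\rho\omega+\sigma\bar\omega-\tau,&X'&=\tau\bar\xi+\bar\tau\xi,\\
U'&=\tau\bar\omega+\bar\tau\omega-\gamma-\bar\gamma,&\rho'&=\rho^2+|\sigma|^2,&\sigma'&=2\rho\sigma+\Psi_0,\\
\alpha'&=\rho\alpha+\bar\sigma\beta,&\beta'&=\rho\beta+\sigma\alpha+\Psi_1,&\gamma'&=\tau\alpha+\bar\tau\beta+\Psi_2,\\
\lambda'&=\rho\lambda+\bar\sigma\mu,&\mu'&=\rho\mu+\sigma\lambda+\Psi_2,&\nu'&=\tau\lambda+\bar\tau\mu+\Psi_3 .
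\end{align*}
For $0\le j\le3$ the Bianchi equations are
\begin{align}
\Psi_{j+1}'-\bar m\Psi_j&=(4-j)\rho\Psi_{j+1}-(4-2j)\alpha\Psi_j-j\lambda\Psi_{j-1},\tag{$A_j$}\\
n\Psi_j-m\Psi_{j+1}&=j\nu\Psi_{j-1}+\big((4-2j)\gamma-(j+1)\mu\big)\Psi_j\notag\\
&\qquad+\big((2j-2)\beta-(4-j)\tau\big)\Psi_{j+1}+(3-j)\sigma\Psi_{j+2}.\tag{$B_j$}
\end{align}

Put $\vs=\delta^{1/2}$ and
\[
v=\delta\tv,\qquad (U,\omega,\nu)=\delta(\tilde U,\tilde\omega,\tilde\nu),\qquad \phi_0=\delta\Psi_0,\qquad\phi_1=\vs\Psi_1,\qquad\phi_j=\Psi_j\quad(j\ge2).
\]
Then $n=\pa_s+\tilde U\pa_{\tv}+X$ and $m=\tilde\omega\pa_{\tv}+\xi$. The radial equations become equations in $\tv$ that are polynomial in $\vs$. The combinations $\delta B_0$, $\vs^3A_0+\vs B_1$, $\delta(A_1+B_2)$, $\delta(A_2+B_3)$ and $\delta A_3$ are
\begin{align*}
n\phi_0-\vs m\phi_1&=(4\gamma-\mu)\phi_0+\cdots,\\
(\pa_{\tv}+n)\phi_1-\vs\bar m\phi_0-\vs m\phi_2&=2(\gamma-\mu)\phi_1+\cdots,\\
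(\pa_{\tv}+\delta n)\phi_2-\vs\bar m\phi_1-\delta m\phi_3&=-\lambda\phi_0+\cdots,\\
(\pa_{\tv}+\delta n)\phi_3-\delta\bar m\phi_2-\delta m\phi_4&=\cdots,\\
\pa_{\tv}\phi_4-\delta\bar m\phi_3&=\cdots.
\end{align*}
The dots stand for $\vs$ times polynomials in $\vs$ and the undifferentiated unknowns. Together with the radial equations, this is a symmetric hyperbolic system with time function $s+\tv$. Its coefficients are smooth in $\vs$ up to $\vs=0$.

On $\tv=0$ we take the data of $g$. On $s=s_0$ we take $\Psi_0$ to be that of $g$ plus $\delta^{-1}t^{-1}\pa_{\tv}\pi$. Here $\pi(\tv,\theta)$ is the increment of $\sigma$ that corresponds to adding $\Pi$ to the shear.

Given $\phi_0$ on a hypersurface $s=\text{const}$, the radial equations and $(A_j)$ determine the other unknowns there, and $(B_0)$ then gives $\pa_s\phi_0$. The rescaled forms of these equations are regular in $\vs$. So all derivatives of the solution on the two initial hypersurfaces are determined, and they are smooth in $\vs$. Following Rendall \cite{Re}, we subtract a smooth function with these derivatives. This reduces the problem to a Cauchy problem with zero data and a smooth source.

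At $\vs=0$ the system can be solved explicitly. The unknowns $\xi,X,\rho,\alpha,\beta,\gamma,\lambda,\mu$ keep their values from $C$. Also $\tilde U=0$ and $\pa_s\phi_0=-\mu\phi_0$. Thus
\[
\phi_0=t^{-1}\pa_{\tv}\pi,\qquad \sigma=\sigma|_C+t^{-1}\pi .
\]
The other unknowns solve linear ordinary differential equations. This solution exists on a compact domain of dependence containing $\{s_0\le s\le-1,\ 0\le\tv\le3\}$. By Cauchy stability, the solution exists there for all small $\vs$, and it is smooth in $\vs$.

For $\vs>0$ the solution comes from a vacuum metric. Indeed, the local vacuum development of the characteristic data \cite{Re,Lu} can be put in our gauge by solving ordinary differential equations. It then agrees with our solution by uniqueness. The same holds for the development of any later spacelike slice, so the vacuum property propagates.

The tensor $\pa_vg_\delta=2\nabla\ell$ is expressed by $\rho,\sigma,\tau,\gamma$ and the tetrad, which gives \eqref{pulse}. Finally $g_\delta^{sv}=-1$, $g_\delta^{ss}=0$ and $g_\delta^{vv}=-2U+2|\omega|^2=o(\delta)$. Hence $d(v+\delta s/|s_0|)$ is timelike.
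\end{proof}

\section{The initial data}\label{sec:proof}

\subsection{Extension to infinity}

\begin{lemma}\label{lem:ext}
Let $(\bar g,k)$ be a smooth solution of the constraints on $\{|x|\le1\}$. Suppose that the restrictions of $\bar g_{ij}-\delta_{ij}$, $\pa\bar g$ and $k$ to the unit sphere have $C^2$ norm at most $\ep$, with $\ep$ small. Then $(\bar g,k)$ extends to a smooth solution on $\R^3$, and the left side of \eqref{small} is at most $C\ep$ for $|x|\ge1$.
\end{lemma}

\begin{proof}
Write $\bar g_{ij}=\delta_{ij}+h_{ij}$, and let
\[
\|f\|_{j,b}=\sup_{R\ge1}R^b\|f(R\,\cdot)\|_{W^{j,4}(1\le|x|\le2)} .
\]
We first extend $(h,k)$ smoothly, with support in $|x|\le2$ and with $\|h\|_{2,1}+\|k\|_{1,2}\lesssim\ep$. To do so, take any smooth extension. Cut off its Taylor polynomial in $|x|-1$, of degree $1$ for $h$ and $0$ for $k$, at unit scale. Cut off the remainder at a scale tending to zero. The remainder then tends to zero in these norms.

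The linearized constraint operator at the flat data is $(\pa_i\pa_jH_{ij},\pa_j\pi_{ij})$, where $H_{ij}=h_{ij}-\delta_{ij}\tr h$ and $\pi_{ij}=k_{ij}-\delta_{ij}\tr k$. We invert it with the conic operators of Mao--Tao \cite{MT}. For $\varphi\in C^\infty(\mathbb S^2)$ with integral $1$, let
\[
K_i=\varphi(x/|x|)\,x_i/|x|^3,\qquad K_{ij}=x_iK_j .
\]
Then $\pa_iK_i$ is the Dirac mass and $\pa_jK_{ij}=K_i$. So the system with right side $(f_0,f_i)$ is solved by
\[
H_{ij}=K_{ij}*f_0,\qquad \pi_{ij}=K_i*f_j+K_j*f_i-K_{ij}*\pa_lf_l .
\]

Split $f$ by an angular partition of unity into pieces supported over small caps, and for each piece take $\varphi$ supported in the same cap. This gives a right inverse $S$ for which $Sf(x)$ depends only on the values of $f$ in the ball of radius $|x|$. If $f$ vanishes on the unit ball, then so does $Sf$, and $(h',k')=Sf$ satisfies
\[
\|h'\|_{2,1}+\|k'\|_{1,2}\lesssim\|f\|_{0,4}.
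\]
Here the nearby annuli are estimated by the Calder\'on--Zygmund theorem, and the others by $\|f\|_{L^1}\lesssim\|f\|_{0,4}$.

The nonlinear terms in the constraints are of the form $h\pa^2h$, $(\pa h)^2$, $k^2$, $h\pa k$ and $k\pa h$. They obey quadratic Lipschitz bounds in $\|\cdot\|_{0,4}$. By the contraction principle there is $f$, vanishing on the unit ball, with $\|f\|_{0,4}\lesssim\ep$, such that $(h,k)+Sf$ solves the constraints. Near $\{|x|\ge1\}$ the equation for $f$ has smooth data, and it is an elliptic system of order zero, since its principal part is a small perturbation of the identity. So $f$ is smooth. The pointwise bounds follow from $W^{1,4}\subset C^0$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
We use the following theorem of An--Luk \cite{AL}. There is a universal constant $b$ with the following property. Pose smooth characteristic data on an incoming Minkowski cone and on the outgoing null hypersurface from its unit sphere. Let $v\in[0,\delta]$ be the affine parameter on the latter, with $\pa_vr=1$ on that sphere, and let $\hat\chi$ be its shear. Suppose that $a\ge b$, $\delta a^{1/2}b<1$, and
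\[
\sum_{i\le7}\|\slashed\nabla^i\hat\chi\|_{L^\infty_vL^2(\mathbb S^2)}\le a^{1/2},\qquad \inf_\theta\int_0^\delta|\hat\chi|^2\,dv\ge4ba^{1/2}\delta .
\]
Then the development of these data contains a closed trapped surface.

Choose $\Pi=\Lambda\sum_{n=1}^5p_n(\tv)Y_n$, where $p_n\in C_c^\infty(0,1)$ are orthonormal in $L^2$. Then $\int|\Pi|^2d\tv=c_0\Lambda^2$ for all $\theta$, with $c_0>0$.

The metric $g$ is flat on $\D_2$. So by \eqref{pulse}, the shear of $g_\delta$ on the outgoing null hypersurface $\{s=-2\}$ is $\Pi(v/\delta)$, up to an error of size $\delta^{1/2}$ with all angular derivatives. Take $a^{1/2}=C_0\Lambda$ with a fixed large $C_0$. If $\Lambda$ is a large enough absolute constant, the hypotheses of An--Luk hold for all small $\delta$. Thus a trapped surface forms in the development of $\{s=-2,\ 0\le v\le\delta\}$ and the flat part of $C$.

By \eqref{blue}, we can choose $R$ with $\log R\in1+5\mathbb N$ such that the value $B_R$ of $B$ at $t=R$ is at least $\Lambda/\ep$. Choose $s_0$ so that $s>s_0$ on $C\cap\{t\le2R\}$. Attach $g_\delta$ to $\D$ along $C$. Near $t=R$ we use the coordinates of Lemma~\ref{lem:gauge}, extended smoothly across $C$. Their relation to $(s,v,\theta)$ does not depend on $\delta$, and on $C$
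\[
dv=-g(n,\cdot)=-\frac{du}{2B}.
\]
By \eqref{blue}, $|\pa_\theta s|\lesssim\ep^2Bt$. So the spheres $s=\text{const}$ have bounded slope in these coordinates, and the components of $\Pi$ are bounded by $C\Lambda$.

Consider the ball
\[
\Sigma=\{t=R,\ r\le R+5B_R\delta\}.
\]
By Lemma~\ref{lem:gauge} and \eqref{pulse}, on $\Sigma$ the glued metric satisfies
\[
|g-\mk|+R|\pa g|\lesssim\ep+\Lambda/B_R+o(1)\lesssim\ep\qquad\text{as }\delta\to0 .
\]
On $\pa\Sigma$ we have $v/\delta=\frac52+o(1)$, so $\Pi$ vanishes there. Hence the restrictions of the metric and of its first derivatives to $\pa\Sigma$ converge, in $C^2(\mathbb S^2)$, to those on the sphere $C\cap\{t=R\}$. The latter are within $O(\ep)$ of their flat values after scaling.

We check that the trapped surface lies in the development of $\Sigma$. A past directed causal curve from it either enters $\D$ directly, or meets $\{s=-2\}$ at a point with $v\le\delta$. In the second case $s$ does not increase from then on. So the time function of Lemma~\ref{lem:pulse} keeps the curve in $\{v\le2\delta\}$, until it meets $\Sigma$ or enters $\D$. A past directed causal curve cannot leave $\D$, and $t$ increases along it. In every case the curve meets the interior of $\Sigma$.

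Fix $\delta$ small, rescale $\Sigma$ to the unit ball, and apply Lemma~\ref{lem:ext}. This gives smooth data satisfying \eqref{small} with $C\ep$ in place of $\ep$, for which the development of the unit ball contains a trapped surface. Shrinking the data by a factor $\tau<1$ replaces the unit ball by the ball of radius $\tau$, and replaces $C\ep$ by $C\ep/\tau$. Since $\ep$ can be taken arbitrarily small for each $\tau$, the theorem follows.\qed

\subsection{Proof of Corollary~\ref{local}}
Use normal coordinates at $p$. After a dilation we may assume that $(\bar g_0,k_0)$ is close to the flat data in $W^{2,4}\times W^{1,4}$ on the unit ball $U$.

Let $\tau$ be small. The construction above gives data whose development from $\{|x|<\tau\}$ contains a trapped surface. We may take these data to be within $\tau^3$ of the flat data, both in $C^1\times C^0$ and in $W^{2,4}\times W^{1,4}(|x|\ge\tau)$. Interpolate between them and $(\bar g_0,k_0)$ on $\tau\le|x|\le2\tau$.

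We have $(\bar g_0)_{ij}-\delta_{ij}=O(|x|^2)$ and $k_0=O(|x|)$. So the result differs from $(\bar g_0,k_0)$ by $O(\tau)$ in $C^1\times C^0$, and by $O(\tau^{3/4})$ in $W^{2,4}\times W^{1,4}(|x|\ge\tau)$. The error in the constraints vanishes for $|x|\le\tau$ and is $O(\tau^{3/4})$ in $L^4$.

The operator $S$ maps $L^4(U)$ to $W^{2,4}\times W^{1,4}(U)$, and it preserves vanishing on $\{|x|\le\tau\}$. As in Lemma~\ref{lem:ext}, the contraction principle gives a smooth correction of size $O(\tau^{3/4})$ in this space, which vanishes for $|x|\le\tau$. Letting $\tau\to0$ proves the corollary.\qed

\end{document}
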